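\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\cS{\mathcal S}
\def\cU{\mathcal U}
\def\cN{\mathcal N}
\def\Id{\mathrm{Id}}
\def\dist{\operatorname{dist}}
\def\diam{\operatorname{diam}}
\def\vol{\operatorname{vol}}
\def\e{\epsilon}

\begin{document}

\title[Quasi-isometric rigidity of horospheres]
{Quasi-isometric rigidity of horospheres \\ in variable negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the intrinsic large scale geometry of horospheres in the universal cover of a closed negatively curved manifold $M$ of dimension at least three. We assume that $M$ is not locally symmetric but has the homotopy type of a locally symmetric space; the last condition always holds in dimension three. We show that every quasi-isometry from a horosphere of $M$ to a horosphere of any closed negatively curved manifold is at bounded distance from a map induced by a commensuration which preserves the marked length spectrum up to scale. Thus the quasi-isometry type of a single horosphere determines the fundamental group and the marked length spectrum, up to finite covers and scaling. We classify the horospheres of $M$ up to quasi-isometry and compute their quasi-isometry groups. As an application, we show that each quasi-isometry class of strong stable leaves of the geodesic flow is a finite union of weak stable leaves.
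\end{abstract}

\maketitle

\section{Introduction}

Horospheres link the geometry of a negatively curved manifold with the dynamics of its geodesic flow, for which they are the strong stable leaves. In a symmetric space a horosphere is a nilpotent Lie group with a left invariant metric. In variable curvature its intrinsic geometry is much less understood. In this paper we study what this geometry remembers about the manifold when it is known only up to quasi-isometry.

\begin{definition}
Let $X$ be the universal cover of a closed Riemannian manifold $M$ of negative sectional curvature. For a point $\xi$ of the ideal boundary $\partial X$ and $p,p'\in X$ we set
$$
b_\xi(p,p')=\lim_{z\to\xi}\,\big(d_X(p,z)-d_X(p',z)\big).
$$
The {\em horosphere} through $p$ centered at $\xi$ is $H=\{p' : b_\xi(p,p')=0\}$. We always equip $H$ with the distance $d_H$ of the induced Riemannian metric.
\end{definition}

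\begin{definition}
A map $q$ between metric spaces is a {\em $K$-quasi-isometry} if its image is $K$-dense and for all $x,y$
$$
K^{-1}\dist(x,y)-K\le \dist(qx,qy)\le K\dist(x,y)+K.
$$
The quasi-isometries of $H$ to itself, modulo maps at bounded distance from the identity, form the {\em quasi-isometry group} $QI(H)$.
\end{definition}

G.~Besson, G.~Courtois, and S.~Hersonsky asked whether the geometry of the horospheres determines the geometry of $M$ when $\dim M\ge3$ \cite{BCH1}. It was known that $M$ is locally symmetric if all horospheres have constant mean curvature \cite{FL,BCG}, which is an extrinsic condition. In \cite{BCH2} they proved that $M$ has constant curvature if one horosphere is flat or, more generally, has non-negative scalar curvature. Under a pinching assumption, a characterization in terms of parallel transport was given in \cite{BCH1}. These theorems single out symmetric metrics by pointwise conditions, and they do not compare two manifolds of variable curvature.

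The large scale geometry of horospheres was studied by G.~Courtois, P.~Lessa, and E.~Sequeira \cite{CLS} for the homogeneous spaces $\R\ltimes_A\R^d$ with $A$ diagonal. They showed that for non-scalar $A$ there are exactly two quasi-isometry classes, distinguished by volume growth. These spaces have no compact quotients.

For closed manifolds there is a natural source of quasi-isometries between horospheres. Let $\Gamma_i$ be the deck group of $X_i\to M_i$, $i=1,2$, and let $\ell_i(\gamma)$ be the translation length of $\gamma\in\Gamma_i$ in $X_i$.

\begin{definition}\label{def comm}
A {\em commensuration} from $M_1$ to $M_2$ is an isomorphism $\alpha:\Gamma_1'\to\Gamma_2'$ between finite index subgroups of $\Gamma_1$ and $\Gamma_2$. We call it {\em isospectral} if there is $c>0$ such that $\ell_2(\alpha(\gamma))=c\,\ell_1(\gamma)$ for all $\gamma\in\Gamma_1'$.
\end{definition}

A commensuration gives a homeomorphism $\partial\alpha:\partial X_1\to\partial X_2$. A horosphere $H_i$ centered at $\xi_i$ is identified with $\partial X_i\setminus\{\xi_i\}$ by following the geodesics issuing from $\xi_i$. Hence if $\partial\alpha(\xi_1)=\xi_2$ we obtain a bijection $\alpha_H:H_1\to H_2$, and it is a quasi-isometry when $\alpha$ is isospectral.

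We prove that there are no other quasi-isometries, provided that $M_1$ is not locally symmetric and either is three-dimensional or has higher dimension and the homotopy type of a locally symmetric space. We make no pinching assumption and no assumption on $M_2$. For such manifolds this settles the large scale form of the question from \cite{BCH1}: the quasi-isometry type of a horosphere carries exactly the same information as its center and the marked length spectrum, up to finite covers and scaling. Whether this spectrum determines the metric is the well-known problem of K.~Burns and A.~Katok \cite{BuK}, which we do not address.

The proof draws on several known techniques. We model a horosphere on a metric associated with a doubling measure, of the kind used in complex analysis by M.~Christ \cite{Chr}. A modulus estimate in the spirit of \cite{HK}, \cite[Section 9]{BK}, and \cite{P2} shows that a quasi-isometry is quasisymmetric at large scales. Its rescaling limits are boundary maps of almost-isometries of the universal covers, a class of maps studied in \cite{KLS,LSL}. We identify the limits by zooming in at points of differentiability, as in pattern rigidity \cite{S,Bi}, and by Ratner's theorem, which also serves to produce commensurators in \cite{E}. We return from the limits to the original map using the fact, due to J.-P.~Otal \cite{O}, that the lengths of periodic orbits determine the cross ratio.

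The results are formulated in Section \ref{results}, and the role of the assumptions is discussed in Section \ref{settings}. Section \ref{proofs} contains the proofs, and Section \ref{leaves} gives an application to the strong stable foliation.

\section{Statement of results on quasi-isometries of horospheres}\label{results}

\noindent{\bf Standing assumptions.} {\it The manifolds $M$, $M_1$, $M_2$ are closed and connected, and carry $C^\infty$ Riemannian metrics of negative sectional curvature. A horosphere of $M$ means a horosphere in its universal cover $X$.}

\begin{definition}
We say that $M$ is of {\em symmetric type} if $\dim M\ge3$ and $M$ is homotopy equivalent to a closed locally symmetric space of negative curvature.
\end{definition}

This is a condition on the fundamental group only. By geometrization \cite{MT}, it holds for every $M$ of dimension three. It also holds for any negatively curved metric on a real, complex, quaternionic, or Cayley hyperbolic manifold of higher dimension, and for the exotic examples in \cite{FJ}.

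Our main result describes all quasi-isometries.

\begin{theorem}\label{main}
Suppose that $M_1$ is of symmetric type and is not locally symmetric, and let $M_2$ be arbitrary. Let $H_i$ be a horosphere of $M_i$ centered at $\xi_i$.

A map $q:H_1\to H_2$ is a quasi-isometry if and only if it is at bounded distance from $\alpha_H$ for an isospectral commensuration $\alpha$ with $\partial\alpha(\xi_1)=\xi_2$.

Moreover, $\partial\alpha$ is uniquely determined by $q$, and for a $K$-quasi-isometry the distance from $q$ to $\alpha_H$ is bounded in terms of $K$, $M_1$, and $M_2$.
\end{theorem}

\begin{corollary}
Let $M_1$ be as in Theorem \ref{main}. Then some horosphere of $M_1$ is quasi-isometric to some horosphere of $M_2$ if and only if $M_1$ and $M_2$ have homotopy equivalent finite covers with proportional marked length spectra.
\end{corollary}

Next we compare the horospheres of one manifold. The boundary maps of the isospectral commensurations from $M$ to itself form a group $\Lambda$ of homeomorphisms of $\partial X$, which contains the deck group $\Gamma$.

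\begin{theorem}\label{classes}
Suppose that $M$ is of symmetric type and is not locally symmetric. Then $\Gamma$ has finite index in $\Lambda$, and
\begin{itemize}
\item[(a)] horospheres centered at $\xi$ and $\eta$ are quasi-isometric if and only if $\eta\in\Lambda\xi$;
\item[(b)] if $H$ is centered at $\xi$, then $QI(H)$ is isomorphic to the stabilizer of $\xi$ in $\Lambda$. It is virtually $\Z$ if $\xi$ is an endpoint of a lift of a closed geodesic, it is finite otherwise, and it is trivial for a residual set of $\xi$.
\end{itemize}
\end{theorem}

In particular, in dimension three we obtain the following dichotomy.

\begin{corollary}
Let $\dim M=3$. Either $M$ has constant curvature, and then all its horospheres are flat planes, or its horospheres fall into continuum many quasi-isometry classes.
\end{corollary}

\section{Other settings}\label{settings}

\noindent{\bf Surfaces and locally symmetric spaces.} Theorem \ref{main} fails in both cases. For a surface, every horosphere is isometric to $\R$. For a locally symmetric space, a horosphere is a nilpotent Lie group, and its dilations already give uncountably many elements of $QI(H)$.
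\vskip.2cm

\noindent{\bf Other homotopy types.} In dimensions four and higher there are negatively curved manifolds which are not of symmetric type \cite{GT}. They are allowed as $M_2$, and the theorem shows that their horospheres are never quasi-isometric to those of $M_1$. We do not know whether the theorem holds when $M_1$ is such a manifold. Our proof uses the Loewner property and the differentiable structure of $\partial X_1$.

\section{Proofs}\label{proofs}

Rescaling the metrics does not affect the statements, so we normalize each geodesic flow to have topological entropy $1$. The entropy is the growth rate of the number of closed geodesics, and it does not change under finite covers. Hence $c=1$ in Definition \ref{def comm}.

We write $C$ for constants that depend only on the manifolds and, when a $K$-quasi-isometry is given, on $K$. They may change from line to line. The symbols $O(1)$, $\lesssim$, and $\asymp$ refer to such constants, and $t^+=\max\{t,0\}$.

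We often use the following standard criterion. A map between length spaces with coarsely dense image is a quasi-isometry if the distance between two points and the distance between their images are each bounded in terms of the other. Its constants depend only on these bounds and on the density constant.

\subsection{Horospheres and cross ratios}
In this subsection $M$ is arbitrary. Let $H$ be a horosphere centered at $\xi$ and let $p\in H$. We call $b_\xi(p,p')$ the {\em height} of $p'$; it increases towards $\xi$. We denote by $H(t)$ the horosphere at height $t$, and by $x_t$ the point of height $t$ on the geodesic from $x\in\partial X\setminus\{\xi\}$ to $\xi$. We identify $x$ with $x_0\in H$. Let
$$
\tau_H(x,y)=\lim_{t\to-\infty}\big(t+\tfrac12 d_X(x_t,y_t)\big)=(x|\xi)_p+(y|\xi)_p-(x|y)_p,
$$
where $(\cdot|\cdot)_p$ is the Gromov product and $\tau_H(x,x)=-\infty$. This is a version of the logarithm of Hamenst\"adt's distance \cite{H1}. Clearly, $\tau_{H(t)}=\tau_H-t$. We recall three properties of $\tau=\tau_H$.
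\vskip.1cm

(H1) For $x\ne y$, the point $x_{\tau(x,y)}$ is within distance $C$ of all sides of the ideal triangle $xy\xi$. Also,
$$
d_X(x_0,y_0)=2\tau(x,y)^++O(1)\quad\text{and}\quad \tau(x,z)\le\max\{\tau(x,y),\tau(y,z)\}+C .
$$

(H2) Each of $d_H(x,y)$, $d_X(x_0,y_0)$, $\tau(x,y)^+$ is bounded in terms of any other.
\vskip.1cm

(H3) There is a measure $\mu_H$ on $\partial X\setminus\{\xi\}$ such that for all $x$ and $t$
$$
\mu_H\{y:\tau(x,y)\le t\}\asymp e^t.
$$

The first property holds since $X$ is Gromov hyperbolic. The second one follows from the first and the inequalities $d_X\le d_H\le\frac2b\sinh(\frac b2d_X)$, where $-b^2$ is a lower bound for the curvature \cite{HI}. The measure in (H3) is the Margulis measure, see \cite{H1}. In terms of the Patterson--Sullivan density $(\nu_p)$ it is given by $d\mu_H(y)=e^{b_y(p,y_0)}d\nu_p(y)$ for any $p\in X$. If we take $p=x_t$, then on the set in (H3) the factor is $\asymp e^t$, and the $\nu_p$-measure of this set is $\asymp1$ by compactness of $M$.

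By (H1) and (H3), for any fixed $k\ge0$ and all $t\ge0$,
\begin{equation}\label{count}
\begin{gathered}
\text{the largest number of points in }\{y:\tau(x,y)\le t\}\\
\text{with pairwise values of $\tau$ greater than $k$ is }\asymp_k e^t.
\end{gathered}
\end{equation}

The {\em cross ratio} of four distinct points of $\partial X$ is
$$
[x,y,z,w]=(x|z)_p+(y|w)_p-(x|w)_p-(y|z)_p .
$$
It is continuous and independent of $p$, and
\begin{equation}\label{cross}
\tau_H(x,y)-\tau_H(x,z)=[x,\xi,z,y].
\end{equation}
By a theorem of Otal \cite{O}, the boundary map of an isomorphism preserving the marked length spectrum preserves the cross ratio. Applied to finite covers, this shows that $\partial\alpha$ preserves the cross ratio for any isospectral commensuration $\alpha$.

\begin{lemma}\label{induced}
Let $\kappa:\partial X_1\to\partial X_2$ be a homeomorphism that preserves the cross ratio and maps the center of $H_1$ to the center of $H_2$. Then there is $c\in\R$ such that
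$$
\tau_{H_2}(\kappa x,\kappa y)=\tau_{H_1}(x,y)+c\quad\text{for all }x,y,
$$
and $\kappa:H_1\to H_2$ is a quasi-isometry with constants depending only on the manifolds and on a bound for $|c|$.
\end{lemma}

\begin{proof}
The difference $\tau_{H_2}(\kappa x,\kappa y)-\tau_{H_1}(x,y)$ is symmetric in $x\neq y$ and, by \eqref{cross}, does not depend on $y$. Hence it is constant. The second assertion follows from (H2).
\end{proof}

This proves the ``if'' part of Theorem \ref{main}.

\subsection{Coordinates for manifolds of symmetric type}
Let $M$ be of symmetric type. Then $\Gamma$ is a uniform lattice in the isometry group $G$ of a rank one symmetric space $Y$ with $\dim Y=\dim M\ge3$. Lifting a homotopy equivalence gives a continuous $\Gamma$-equivariant quasi-isometry $\Psi:Y\to X$, and we use it to identify $\partial Y$ with $\partial X$. The identity component $G^\circ$ is simple, has finite index in $G$, and acts transitively on pairs of distinct points of $\partial Y$.

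We write $\partial Y=N\cup\{\infty\}$, where $N\subset G^\circ$ is a maximal unipotent subgroup, acting on itself by left translations. It is a Carnot group of dimension at least two. We denote its identity by $0$, its dilations by $\delta_s$, and its Carnot--Carath\'eodory distance by $d$, and we set $|x|=d(0,x)$. The open ball $B(x,\rho)$ has Haar measure $\rho^Q$, where $Q\ge2$ is the homogeneous dimension. Every element of $G$ fixing $\infty$ acts on $N$ as a similarity, and is the composition of a graded automorphism and a left translation.

We identify $Y$ with $N\times\R$ so that $t\mapsto(x,t)$ is a unit speed geodesic from $x$ to $\infty$, and so that for $p=(x,t)$ the similarity $s_p(y)=x\,\delta_{e^t}y$ extends to the isometry $(y,t')\mapsto(s_py,t+t')$. Let $o=(0,0)$, so that $s_p(o)=p$.

For $g\in G$ let $H_g$ be the horosphere in $X$ centered at $g\infty$ and passing through $\Psi(go)$. The curve $t\mapsto\Psi(g(0,t))$ crosses all horospheres centered at $g\infty$, and so every horosphere has the form $H_g$. For $p\in Y$ and $x\ne y$ in $N$ we define
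$$
\beta_g(p)=b_{g\infty}(\Psi(go),\Psi(gp))\quad\text{and}\quad \sigma_g(x,y)=\beta_g\big(x,\log d(x,y)\big),
$$
and we set $\sigma_g(x,x)=-\infty$. These functions are jointly continuous in all variables, depend on $g$ only through the coset $\Gamma g$, and satisfy
\begin{equation}\label{shift}
\sigma_{gs_p}(x,y)=\sigma_g(s_px,s_py)-\beta_g(p).
\end{equation}
Let $\mu_g$ be the measure on $N$ given by $\mu_g(E)=\mu_{H_g}(gE)$.

\begin{lemma}\label{dictionary}
There is $\lambda\ge1$ such that for all $g\in G$, $x,y\in N$, and $p,p'\in Y$,
\begin{itemize}
\item[(a)] $|\beta_g(p)-\beta_g(p')|\le\lambda\, d_Y(p,p')+C$;
\item[(b)] $\beta_g(x,t')-\beta_g(x,t)\ge\lambda^{-1}(t'-t)-C\,$ for $t'\ge t$;
\item[(c)] $\sigma_g(x,y)=\tau_{H_g}(gx,gy)+O(1)$;
\item[(d)] $\mu_g(B(x,e^t))\asymp e^{\beta_g(x,t)}$ for all $t$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) holds since $\Psi$ is a quasi-isometry. The curve $t\mapsto\Psi(g(x,t))$ is a quasi-geodesic with uniform constants. By the Morse lemma it stays within distance $C$ of the geodesic from $gx$ to $g\infty$, along which the height is an arc length parameter. Hence
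\begin{equation}\label{along}
|\beta_g(x,t')-\beta_g(x,t)|=d_X\big(\Psi(g(x,t')),\Psi(g(x,t))\big)+O(1).
\end{equation}
Since $\beta_g(x,t)$ is continuous and tends to $+\infty$ with $t$, we obtain (b).

By homogeneity and compactness of the unit sphere in $N$, the point $(x,\log d(x,y))$ is within distance $C$ of all sides of the ideal triangle $xy\infty$ in $Y$. Its image under $\Psi\circ g$ has the same property for the corresponding triangle in $X$. Any two points with this property are at bounded distance, so (c) follows from (H1). By (b) and (c), the set $gB(x,e^t)$ lies between the two sets $\{z:\tau_{H_g}(gx,z)\le\beta_g(x,t)\pm C\}$. Now (d) follows from (H3).
\end{proof}

In particular, for all $x\in N$, $\rho>0$, and $k\ge1$,
\begin{equation}\label{doubling}
k^{1/\lambda}\lesssim\frac{\mu_g(B(x,k\rho))}{\mu_g(B(x,\rho))}\lesssim k^{\lambda}.
\end{equation}

For $\eta\in\partial Y$ we take a unit speed ray $\eta(t)$ in $Y$ converging to $\eta$ and define
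$$
\vartheta(\eta)=\liminf_{t\to\infty}\,t^{-1}\,d_X\big(\Psi(\eta(0)),\Psi(\eta(t))\big).
$$
This does not depend on the ray. By \eqref{along}, for $x\in N$,
\begin{equation}\label{rate}
\vartheta(gx)=\liminf_{t\to-\infty}\frac{\beta_g(x,t)}t\quad\text{and}\quad
\vartheta(g\infty)=\liminf_{t\to+\infty}\frac{\beta_g(x,t)}t .
\end{equation}
At the attracting fixed point of $\gamma\in\Gamma$ the function $\vartheta$ equals the ratio of the translation lengths of $\gamma$ in $X$ and in $Y$. Thus if $\vartheta$ is constant, the marked length spectra of $M$ and $\Gamma\backslash Y$ are proportional. By the theorem of U.~Hamenst\"adt \cite{H2}, which relies on \cite{BCG}, the two manifolds are then homothetic. So
\begin{equation}\label{nonconst}
\text{if $M$ is not locally symmetric, then $\vartheta$ is not constant.}
\end{equation}

\begin{lemma}\label{discrete}
If $M$ is not locally symmetric, then $\Lambda$ is the group of all elements of $G$ that preserve the cross ratio of $X$, and it contains $\Gamma$ as a subgroup of finite index. There is a neighborhood $\cU$ of $\Id$ in $G$ which contains no conjugate of a non-trivial element of $\Lambda$.
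\end{lemma}

\begin{proof}
Let $\Lambda'$ be the closed subgroup of $G$ preserving the cross ratio of $X$. If $g\in\Lambda'$, then $\sigma_g-\sigma_{\Id}$ is bounded off the diagonal by Lemmas \ref{induced} and \ref{dictionary}(c). Hence $\beta_g-\beta_{\Id}$ is bounded, and $\vartheta\circ g=\vartheta$ by \eqref{rate}. It follows from \eqref{nonconst} that $\Lambda'$ does not contain $G^\circ$. The Lie algebra of $\Lambda'$ is invariant under $\Gamma$, so it is an ideal by the Borel density theorem, and thus it is trivial. Therefore $\Lambda'$ is a uniform lattice containing $\Gamma$ with finite index, and the existence of $\cU$ follows from cocompactness.

Each element of $\Lambda'$ commensurates $\Gamma$ and preserves $\vartheta$, so it lies in $\Lambda$. Conversely, each element of $\Lambda$ belongs to $G$ by Mostow rigidity \cite{Mo2} and preserves the cross ratio by Otal's theorem.
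\end{proof}

\subsection{Quasi-isometries and moduli of curves}\label{moduli}
In Sections \ref{moduli}--\ref{return} both $M_1$ and $M_2$ are of symmetric type. We add an index $i=1,2$ to the objects defined above, and take $\lambda$ which works for both manifolds.

Let $q:H_{g_1}\to H_{g_2}$ be a $K$-quasi-isometry. In coordinates it becomes the map
$$
\phi=g_2^{-1}\circ q\circ g_1:N_1\to N_2 .
$$

\begin{proposition}\label{coarse qs}
We have $Q_1=Q_2$, and for all $x,y\in N_1$,
$$
\big|\,\sigma^2_{g_2}(\phi x,\phi y)^+-\sigma^1_{g_1}(x,y)^+\big|\le C.
$$
\end{proposition}

We begin by replacing $d_H$ with a conformal metric. We drop the index, write $\mu=\mu_g$, and set
$$
R(x,V)=\sup\{\rho:\mu(B(x,\rho))\le V\}\quad\text{and}\quad r(x)=R(x,1).
$$
By \eqref{doubling} these numbers are positive and finite, and $\mu(B(x,R(x,V)))\asymp V$. The function $r$ is $1$-Lipschitz since $B(y,\rho-d(x,y))\subset B(x,\rho)$. Let $D$ be the length metric on $N$ with the element $ds/r$, where $ds$ is the length element of $d$. Then $\log r$ is $1$-Lipschitz for $D$, and so
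\begin{equation}\label{local}
D(x,y)\le k\quad\text{implies}\quad e^{-k}\le r(y)/r(x)\le e^k\;\text{ and }\;d(x,y)\le e^kr(x).
\end{equation}
Conversely, \eqref{doubling} gives $r\gtrsim_k r(x)$ on $B(x,2kr(x))$, and hence $d(x,y)\le kr(x)$ implies $D(x,y)\lesssim_k1$. Thus $(N,D)$ is a proper length space. For any fixed $k>0$ its ball $B_D(x,k)$ lies between two $d$-balls centered at $x$ of radii $\asymp_k r(x)$. This ball has $\mu$-measure $\asymp_k1$ and Haar measure $\asymp_k r(x)^Q$.

Consequently, each of $D(x,y)$ and $\mu(B(x,d(x,y)))\asymp e^{\sigma_g(x,y)}$ is bounded in terms of the other. By Lemma \ref{dictionary}(c) and (H2), the map $g:(N,D)\to H_g$ is a quasi-isometry with uniform constants. So $\phi:(N_1,D_1)\to(N_2,D_2)$ is a $C$-quasi-isometry. We fix a coarse inverse $\bar\phi$ with controlled constants.

For a non-empty set $E\subset N$ let $\vol E$ be the $\mu$-measure of its $1$-neighborhood for $D$. It is comparable to the largest cardinality of a $1$-separated subset of $E$. Hence it changes by a bounded factor under $\phi$, under $\bar\phi$, and under passing to a neighborhood of bounded radius. By \eqref{local} and \eqref{doubling},
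\begin{equation}\label{vol}
\vol B(x,\rho)\asymp1+\mu(B(x,\rho)).
\end{equation}

We will use the {\em Loewner property} of Carnot groups of dimension at least two \cite[Sections 5 and 6]{HK}. It says that for each $k$ there is $m(k)>0$ with the following property. Let $E_0,E_1\subset N$ be disjoint non-degenerate continua with $d(E_0,E_1)\le k\min\{\diam E_0,\diam E_1\}$. If $f\ge0$ is a Borel function with $\int f\,ds\ge1$ along every rectifiable curve from $E_0$ to $E_1$, then $\int_Nf^Q\ge m(k)$ with respect to Haar measure.

\begin{lemma}\label{capacity}
Suppose that $Q_1\ge Q_2$. There are constants $V_0,L_0\geq 2$ such that the following holds for all $V\ge V_0$, $L\ge L_0$, and $k\ge1$. If $x,y\in N_1$ satisfy
$$
d(x,y)\le k\,R_1(x,V)\quad\text{and}\quad d(\phi x,\phi y)\ge L\,R_2(\phi x,V),
$$
then $\;V^{-(Q_1-Q_2)/\lambda}\,(\log L)^{1-Q_1}\gtrsim_k1$.
\end{lemma}

\begin{proof}
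Let $x'=\phi x$, $R=R_1(x,V)$, $R'=R_2(x',V)$, and $B'=B(x',R')$.

First we construct two continua in $N_1$. Let $E_0$ be the closed $C$-neighborhood of $\bar\phi(B')$ for $D_1$. Since $B'$ is connected, for a sufficiently large $C$ this is a continuum containing $x$. We have $\vol E_0\asymp\vol B'\asymp V$ and $E_0\subset B(x,2\diam E_0)$. If $V_0$ is large, \eqref{vol} gives $\mu_1(B(x,2\diam E_0))\gtrsim V$, and hence $\diam E_0\gtrsim R$ by \eqref{doubling}.

The curve $s\mapsto x'\delta_s(x'^{-1}\phi y)$, $s\ge1$, starts at $\phi y$, tends to infinity, and stays outside $B(x',LR')$. Let $E_1$ be the closed $C$-neighborhood of the image under $\bar\phi$ of an initial arc of this curve. This is a continuum containing $y$, and we take the arc so long that $\diam E_1\ge\diam E_0$. Then
\begin{equation}\label{relative}
d(E_0,E_1)\le kR\lesssim k\min\{\diam E_0,\diam E_1\}.
\end{equation}

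Next we define three functions on $N_2$:
$$
a(z)=R'+d(x',z),\qquad \theta=r_2/a,\qquad v=\min\{\log(a/R'),\,\log L\}.
$$
Since $r_2(x')\le R'$, we have $\theta\le1$. Hence $\log a$ and $v$ are $1$-Lipschitz for $D_2$, and $\log\theta$ is $2$-Lipschitz. The ball $B(z,a(z))$ contains $B'$, so \eqref{doubling} yields
\begin{equation}\label{theta}
\theta\lesssim V^{-1/\lambda}.
\end{equation}
Also, $v\circ\phi\le C$ on $E_0$ and $v\circ\phi\ge\log L-C$ on $E_1$. Thus if $L_0$ is large, the $D_1$-distance between $E_0$ and $E_1$ is at least $1$.

Let $\cN$ be a maximal $1$-separated subset of $(N_1,D_1)$. For $z\in\cN$ we set $w(z)=\theta(\phi z)$ if $a(\phi z)\le C_1LR'$, and $w(z)=0$ otherwise. The image of $B_{D_1}(z,3)$ under $\phi$ lies within a bounded $D_2$-distance of $\phi z$. Therefore, for a sufficiently large constant $C_1$, \eqref{local} shows that the oscillation of $v\circ\phi$ on $B_{D_1}(z,3)$ is $\lesssim w(z)$. Let
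$$
f=\sum_{z\in\cN}\frac{w(z)}{r_1(z)}\,\mathbf 1_{B_{D_1}(z,3)} .
$$
A rectifiable curve from $E_0$ to $E_1$ can be divided into arcs of $D_1$-length between $1/2$ and $1$. Each arc lies in one of the balls $B_{D_1}(z,3)$ and has $d$-length $\asymp r_1(z)$. Hence the increment of $v\circ\phi$ between its endpoints is $\lesssim\int f\,ds$ over the arc. Adding these estimates we obtain $\int f\,ds\gtrsim\log L$ over the whole curve. By \eqref{relative} and the Loewner property,
\begin{equation}\label{lower}
\int_{N_1}f^{Q_1}\gtrsim_k(\log L)^{Q_1}.
\end{equation}

To estimate the integral from above, we note that the families $B_{D_1}(z,3)$ and $B_{D_2}(\phi z,1)$, $z\in\cN$, have bounded multiplicity. The second one gives
$$
\sum_{z\in\cN}w(z)^{Q_2}\lesssim\sum_{w(z)\ne0}\int_{B_{D_2}(\phi z,1)}a^{-Q_2}\lesssim\int_{\{a\le CLR'\}}a^{-Q_2}\lesssim\log L .
$$
Using the first one and \eqref{theta} we get
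$$
\int_{N_1}f^{Q_1}\lesssim\sum_{z\in\cN}w(z)^{Q_1}\lesssim V^{-(Q_1-Q_2)/\lambda}\log L .
$$
Together with \eqref{lower}, this proves the lemma.
\end{proof}

\noindent{\bf Proof of Proposition \ref{coarse qs}.}
Suppose that $Q_1>Q_2$ and fix $x\in N_1$. By \eqref{vol} and \eqref{doubling},
$$
\vol\phi\big(B(x,kR_1(x,V))\big)\gtrsim k^{1/\lambda}V\quad\text{and}\quad \vol B(\phi x,L_0R_2(\phi x,V))\lesssim V.
$$
Hence there is $k$ such that for every $V\ge V_0$ some point $y$ satisfies the assumptions of Lemma \ref{capacity} with $L=L_0$. Letting $V\to\infty$ we obtain a contradiction. The same argument for $\bar\phi$ excludes $Q_2>Q_1$, and so $Q_1=Q_2$.

Now let $x\ne y$ be arbitrary and let $V=V_0+\mu_1(B(x,d(x,y)))$. Then $d(x,y)\le R_1(x,V)$. Since $Q_1>1$, Lemma \ref{capacity} with $k=1$ shows that $d(\phi x,\phi y)\le CR_2(\phi x,V)$. Hence $\mu_2(B(\phi x,d(\phi x,\phi y)))\lesssim V$, and by Lemma \ref{dictionary}(d)
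$$
\sigma^2_{g_2}(\phi x,\phi y)^+\le\sigma^1_{g_1}(x,y)^++C.
$$
The opposite inequality follows by applying this to $\bar\phi$ and the points $\phi x,\phi y$. Indeed, $\bar\phi\phi$ is at bounded distance from the identity, so by (H1) it changes $(\sigma^1_{g_1})^+$ by a bounded amount. \hfill$\square$

\subsection{Rescaling limits}
We extend all maps $N_1\to N_2$ to the spheres $\partial Y_i$ by sending $\infty$ to $\infty$.

\begin{definition}
A homeomorphism $F:N_1\to N_2$ is {\em $C$-compatible} with $(g_1,g_2)\in G_1\times G_2$ if there is $c\in\R$ such that
$$
|\sigma^2_{g_2}(Fx,Fy)-\sigma^1_{g_1}(x,y)-c|\le C\quad\text{for all }x\ne y.
$$
\end{definition}

We omit $C$ when its value is not important. This notion depends only on the cosets $\Gamma_ig_i$ and has the following properties.
\vskip.1cm

(C1) If $F$ is $C$-compatible with $(g_1,g_2)$, then for any $p\in Y_1$ and $p'\in Y_2$ the map $s_{p'}^{-1}Fs_p$ is $C$-compatible with $(g_1s_p,g_2s_{p'})$.
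\vskip.1cm

(C2) If $F_j$ is $C$-compatible with $(g_{1,j},g_{2,j})\to(g_1,g_2)$, and $F_j$ converges pointwise to a homeomorphism $F$, then $F$ is $C$-compatible with $(g_1,g_2)$.
\vskip.1cm

(C3) A compatible map is quasisymmetric for the distances $d$.
\vskip.1cm

The first property follows from \eqref{shift}. For the second one, evaluating at one pair $x\ne y$ shows that the constants $c_j$ are bounded, and we pass to the limit. For the third one, by Lemma \ref{dictionary}(a,b) each of the quantities $\sigma_g(x,y)-\sigma_g(x,z)$ and $\log(d(x,y)/d(x,z))$ is bounded above by an increasing function of the other which tends to $-\infty$ at $-\infty$.

Now we rescale $\phi$. Let $p=(x,t)\in Y_1$ and suppose that $T=\beta^1_{g_1}(p)\ge0$. We choose a point $p'=(\phi x,t')$ with $\beta^2_{g_2}(p')=T$ and set
$$
\phi_p=s_{p'}^{-1}\,\phi\, s_p,\qquad u=g_1s_p,\qquad u'=g_2s_{p'}.
$$
Then $\phi_p(0)=0$, and by Proposition \ref{coarse qs} and \eqref{shift}, for all $y,z\in N_1$,
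\begin{equation}\label{rescaled}
\big|\max\{\sigma^2_{u'}(\phi_py,\phi_pz),-T\}-\max\{\sigma^1_u(y,z),-T\}\big|\le C.
\end{equation}

\begin{lemma}\label{limits}
Consider a sequence of $K$-quasi-isometries between horospheres of $M_1$ and $M_2$, and points $p_j$ as above with $T_j\to\infty$. Let $F_j$, $u_j$, $u_j'$ be the corresponding $\phi_p$, $u$, $u'$. After passing to a subsequence, there are $\gamma_j\in\Gamma_1$ and $\gamma_j'\in\Gamma_2$ such that $\gamma_ju_j\to u_*$, $\gamma_j'u_j'\to u_*'$, and $F_j$ converges uniformly on $\partial Y_1$ to a homeomorphism $F$ compatible with $(u_*,u_*')$.
\end{lemma}

\begin{proof}
The convergence of the cosets follows from cocompactness. Since $\beta_g(o)=0$, Lemma \ref{dictionary}(a,b) shows that $\beta_g(y,t)\to\pm\infty$ as $t\to\pm\infty$, uniformly in $g$ and in $y$ from a compact set. Hence \eqref{rescaled} with $y=0$ implies that the maps $F_j$ are uniformly bounded on compact sets, and that $|F_jz|\to\infty$ as $|z|\to\infty$ uniformly in $j$. It then implies that, for any compact set and $\e>0$, there is $\e'>0$ such that $d(F_jy,F_jz)<\e$ whenever $y,z$ are in this set, $d(y,z)<\e'$, and $j$ is large. By the Arzel\`a--Ascoli argument, a subsequence converges uniformly on $\partial Y_1$ to a map $F$ whose restriction $N_1\to N_2$ is continuous and proper.

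For fixed $y\ne z$ the numbers $\sigma^1_{u_j}(y,z)$ converge, so for large $j$ the truncation in \eqref{rescaled} has no effect. Thus $Fy\ne Fz$ and $|\sigma^2_{u_*'}(Fy,Fz)-\sigma^1_{u_*}(y,z)|\le C$.

The same construction for a coarse inverse gives a continuous injection $N_2\to N_1$. By invariance of domain, $\dim N_1=\dim N_2$ and the image of $F$ is open. It is also closed, and so $F$ is a homeomorphism.
\end{proof}

\subsection{Rigidity of compatible maps}
From now on $M_1$ is not locally symmetric. When $Y_1=Y_2=Y$, we denote by $\cS$ the set of $\kappa\in G$ for which $\gamma\mapsto\kappa\gamma\kappa^{-1}$ restricts to an isospectral commensuration from $M_1$ to $M_2$. The boundary map of this commensuration is $\kappa$. We have $\Gamma_2\cS\Gamma_1=\cS$, and $\kappa^{-1}\kappa'$ belongs to the group $\Lambda$ of $M_1$ for any $\kappa,\kappa'\in\cS$.

\begin{lemma}\label{linear}
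Suppose that $Y_1=Y_2$. If a graded automorphism $A$ of $N$ is compatible with $(g_1,g_2)$, then $g_2Ag_1^{-1}\in\cS$. In particular, $A$ is a similarity.
\end{lemma}

\begin{proof}
Replacing $\Gamma_i$ by $g_i^{-1}\Gamma_ig_i$ and $\Psi_i$ by $\Psi_i\circ g_i$, we may assume that $g_1=g_2=\Id$. Let $A$ be $C$-compatible with this pair, and let $Z$ be the set of all pairs in $G^\circ\times G^\circ$ with which $A$ is $C$-compatible for the same $C$. We claim that
\begin{equation}\label{rates}
\vartheta_2(h_2Ax)=\vartheta_1(h_1x)\quad\text{for all }(h_1,h_2)\in Z\text{ and }x\in\partial Y.
\end{equation}
Indeed, let $x,y\in N$, $y\ne0$. The points $x$ and $x\,\delta_{e^t}y$ are at distance $e^t|y|$, and their images under $A$ are at distance $e^t|Ay|$. Hence $\beta^2_{h_2}(Ax,t)-\beta^1_{h_1}(x,t)$ is bounded in $t\in\R$, and \eqref{rates} follows from \eqref{rate}.

The set $Z$ is closed by (C2). It is invariant on the left under the lattice $\Delta=(\Gamma_1\cap G^\circ)\times(\Gamma_2\cap G^\circ)$. Since $A(nx)=A(n)A(x)$, by (C1) it is invariant on the right under the connected unipotent group
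$$
U=\{(n,A(n)):n\in N\}.
$$
By Ratner's theorem \cite{R}, the closure of $\Delta U$ equals $\Delta W$, where $W\supset U$ is a closed connected subgroup and $\Delta\cap W$ is a lattice in $W$. In particular, $W\subset Z$.

The group $N$ acts minimally on the compact quotients $(\Gamma_i\cap G^\circ)\backslash G^\circ$ \cite{V}. Hence countably many translates of either projection of $W$ cover $G^\circ$, and so both projections are onto. Since the Lie algebra $\mathfrak g$ of $G$ is simple, the Lie algebra of $W$ is either $\mathfrak g\oplus\mathfrak g$ or the graph of an automorphism of $\mathfrak g$. In the first case \eqref{rates} shows that $\vartheta_1$ is constant, contrary to \eqref{nonconst}. Every automorphism of $\mathfrak g$ is induced by an isometry of $Y$, and thus
$$
W=\{(h,\kappa h\kappa^{-1}):h\in G^\circ\}\quad\text{for some }\kappa\in G.
$$
As $\Delta\cap W$ is a lattice in $W$, the groups $\kappa\Gamma_1\kappa^{-1}$ and $\Gamma_2$ are commensurable. Since $U\subset W$, the element $\kappa$ normalizes $N$ and hence fixes $\infty$. Now \eqref{rates} with $x=\infty$ gives $\vartheta_2\circ\kappa=\vartheta_1$. Evaluating this at attracting fixed points we see that $\kappa\in\cS$.

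It remains to show that $A=\kappa$. Using \eqref{rates} again, we obtain
$$
\vartheta_1(h\kappa^{-1}Ax)=\vartheta_2(\kappa h\kappa^{-1}Ax)=\vartheta_1(hx)\quad\text{for all }h\in G^\circ,\;x\in N.
$$
If $\kappa^{-1}Ax\ne x$ for some $x$, then transitivity of $G^\circ$ on pairs of distinct points implies that $\vartheta_1$ is constant, which is again impossible.
\end{proof}

\begin{proposition}\label{compatible}
If a homeomorphism $F:N_1\to N_2$ is compatible with $(g_1,g_2)$, then $Y_1$ and $Y_2$ can be identified, and $g_2Fg_1^{-1}\in\cS$.
\end{proposition}

\begin{proof}
By (C3), the map $F$ is quasiconformal. By Pansu's theorem \cite{P1}, which is classical for abelian $N_i$, it is differentiable almost everywhere. This means that for almost every $x$ the maps $s_{(Fx,t)}^{-1}Fs_{(x,t)}$ converge locally uniformly as $t\to-\infty$ to a graded isomorphism $A_x:N_1\to N_2$. The dimensions of the layers of $N$ determine the symmetric space, so we can identify $Y_1$ with $Y_2$.

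By (C1), (C2), and cocompactness, $A_x$ is compatible with some pair. Hence it is a similarity by Lemma \ref{linear}. A quasiconformal homeomorphism of $N$ whose differential is a similarity almost everywhere is the boundary map of an isometry of $Y$; see \cite{Mo1} for the real hyperbolic space and \cite{P1,CC} in general. Thus $F=s_pA$, where $p=(F0,0)$ and $A$ is a graded automorphism. By (C1), $A$ is compatible with $(g_1,g_2s_p)$, and Lemma \ref{linear} gives $g_2Fg_1^{-1}\in\cS$.
\end{proof}

\subsection{From the limits to the quasi-isometry}\label{return}

\begin{proposition}\label{both}
Suppose that $M_1$ and $M_2$ are of symmetric type and $M_1$ is not locally symmetric. Let $H_i$ be centered at $\xi_i$ and let $q:H_1\to H_2$ be a $K$-quasi-isometry. Then $Y_1=Y_2$, and there are $\kappa\in\cS$ and $c\in[-C,C]$ such that $\kappa\xi_1=\xi_2$ and for all $x,y\in H_1$
$$
d_{H_2}(qx,\kappa x)\le C\quad\text{and}\quad\tau_{H_2}(\kappa x,\kappa y)=\tau_{H_1}(x,y)+c .
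$$
The constant $C$ depends only on $K$, $M_1$, and $M_2$.
\end{proposition}

\begin{proof}
Let $H_i=H_{g_i}$. By Lemma \ref{limits} there is a compatible map, so $Y_1=Y_2$ by Proposition \ref{compatible}. We view $q$ as a map of $\partial Y$ with $q\xi_1=\xi_2$. We fix a round metric on the sphere $\partial Y$, and for any map $f$ of $\partial Y$ we write $\|f\|=\sup_\eta\dist(f\eta,\eta)$. For $p\in Y$ and $\kappa\in\cS$ let
$$
f_{p,\kappa}=(g_1s_p)^{-1}\,\kappa^{-1}q\,(g_1s_p).
$$

First we show that for each $\e>0$ there is $T$, depending only on $\e$, $K$, and the manifolds, such that
\begin{equation}\label{approx}
\text{if }\beta^1_{g_1}(p)\ge T,\text{ then }\|f_{p,\kappa}\|<\e\text{ for some }\kappa\in\cS.
\end{equation}
Otherwise there is a sequence of counterexamples $(q_j,p_j)$ with $T_j\to\infty$, and we apply Lemma \ref{limits} to it. By Proposition \ref{compatible}, $\kappa=u_*'Fu_*^{-1}$ is in $\cS$, and hence so is $\kappa_j=\gamma_j'^{-1}\kappa\gamma_j$. Since $F_j=u_j'^{-1}q_ju_j$, we have
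$$
u_j^{-1}\kappa_j^{-1}q_ju_j=(\gamma_ju_j)^{-1}\kappa^{-1}(\gamma_j'u_j')F_j\;\longrightarrow\;u_*^{-1}\kappa^{-1}u_*'F=\Id
$$
uniformly, which is a contradiction.

Next, there is $\e_0>0$ such that
\begin{equation}\label{unique}
\text{if }\|f_{p,\kappa}\|<\e_0\text{ and }\|f_{p,\kappa'}\|<\e_0,\text{ then }\kappa=\kappa'.
\end{equation}
Indeed, the element $h=(g_1s_p)^{-1}\kappa'^{-1}\kappa\,(g_1s_p)$ of $G$ satisfies $h f_{p,\kappa}=f_{p,\kappa'}$. So it moves each point of an $\e_0$-dense subset of $\partial Y$ by less than $2\e_0$. The group $G$ acts faithfully on $\partial Y$ and properly on triples of distinct points. Hence for small $\e_0$ the element $h$ lies in the neighborhood $\cU$ of Lemma \ref{discrete}. As $h$ is conjugate to an element of $\Lambda$, it is trivial.

We choose $\e<\e_0$ so that $\|f\|<\e$ implies $\|s_z^{-1}fs_z\|<\e_0$ for all $z\in Y$ with $d_Y(o,z)\le1$. We also require that the $\e$-neighborhood of $0$ in $\partial Y$ lies in $B(0,1)$. Let $T$ be given by \eqref{approx}. For $\beta^1_{g_1}(p)\ge T$ let $\kappa_p$ be the element in \eqref{approx}, which is unique by \eqref{unique}.

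If $p_1$ and $p_2$ are two such points and $d_Y(p_1,p_2)\le1$, then $s_{p_2}=s_{p_1}s_z$ with $d_Y(o,z)\le1$. Hence $\|f_{p_2,\kappa_{p_1}}\|<\e_0$, and so $\kappa_{p_1}=\kappa_{p_2}$. By Lemma \ref{dictionary}(b), there is $T'=T+C$ such that the vertical ray issuing upwards from any point of $\{\beta^1_{g_1}\ge T'\}$ stays in $\{\beta^1_{g_1}\ge T\}$. Any two such rays are asymptotic. Therefore $\kappa_p$ equals the same element $\kappa$ for all $p$ with $\beta^1_{g_1}(p)\ge T'$.

Suppose that $\kappa\xi_1\ne\xi_2$. Then $\kappa^{-1}\xi_2=g_1x$ for some $x\in N$. For $p=(x,t)$ with large $t$ we get $f_{p,\kappa}(\infty)=0$, contrary to the choice of $\e$. Thus $\kappa\xi_1=\xi_2$.

Now let $x\in N$ be arbitrary and take $p=(x,t)$ with $\beta^1_{g_1}(p)=T'$. Then $f_{p,\kappa}(0)\in B(0,1)$, that is, $g_1^{-1}\kappa^{-1}qg_1x\in B(x,e^t)$. By Lemma \ref{dictionary}(b,c) we conclude that
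\begin{equation}\label{close}
\tau_{H_1}(\eta,\kappa^{-1}q\eta)\le C\quad\text{for all }\eta\in H_1.
\end{equation}
Let $c$ be the constant given for $\kappa$ by Lemma \ref{induced}. If $\tau_{H_1}(\eta,\zeta)$ is sufficiently large, then \eqref{close} and (H1) give
$$
\tau_{H_2}(q\eta,q\zeta)=\tau_{H_1}(\kappa^{-1}q\eta,\kappa^{-1}q\zeta)+c=\tau_{H_1}(\eta,\zeta)+c+O(1).
$$
Comparing this with Proposition \ref{coarse qs} we obtain $|c|\le C$. Hence $\tau_{H_2}(\kappa\eta,q\eta)\le C$ by \eqref{close}, and (H2) completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $q:H_1\to H_2$ be a $K$-quasi-isometry, where now $M_2$ is arbitrary. To apply Proposition \ref{both} we need to show that $M_2$ is of symmetric type. For this we construct a quasi-isometry from $X_2$ to $X_1$ one horosphere at a time, and we use Proposition \ref{both} for the pair $(M_1,M_1)$ to fit the pieces together.

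We observe that {\em every} horosphere $S$ of $M_2$ is $C$-quasi-isometric to a horosphere of $M_1$. Indeed, each strong stable leaf is dense in the unit tangent bundle of $M_2$ \cite{An}. Hence $S$ is a limit of translates $\gamma_jH_2$, $\gamma_j\in\Gamma_2$, with base points $z_j\in\gamma_jH_2$ converging to a point of $S$. Let $\bar q$ be a coarse inverse of $q$. We choose $\gamma_j'\in\Gamma_1$ so that the points $\gamma_j'\bar q\gamma_j^{-1}z_j$ are bounded. Along a subsequence, these points converge and the horospheres $\gamma_j'H_1$ converge to a horosphere $S'$. Convergence of horospheres is smooth on compact sets \cite[Proposition 1.1]{BCH1}, and so it is pointed Gromov--Hausdorff convergence of the intrinsic metrics. By the diagonal argument, the maps $\gamma_j'\bar q\gamma_j^{-1}$ yield a $C$-quasi-isometry $S\to S'$.

Thus for each $j\in\Z$ there is a $C$-quasi-isometry $f_j:H_2(j)\to S_j$, where $S_j$ is a horosphere of $M_1$. We identify all $H_2(j)$ with $\partial X_2\setminus\{\xi_2\}$. By (H2), the identity map $H_2(j)\to H_2(j+1)$ is a $C$-quasi-isometry. Hence so is $f_{j+1}\bar f_j:S_j\to S_{j+1}$, where $\bar f_j$ is a coarse inverse of $f_j$. By Proposition \ref{both}, it is within distance $C$ of an element $\kappa_j$ of the group $\Lambda$ of $M_1$, and $\kappa_j$ changes $\tau$ by a constant bounded independently of $j$.

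By Lemma \ref{induced}, for $\omega\in\Lambda$ and a horosphere $S$ of $M_1$ centered at $\zeta$, there is a unique horosphere $\omega S$ centered at $\omega\zeta$ such that $\tau_{\omega S}(\omega x,\omega y)=\tau_S(x,y)$. The map $\omega:S\to\omega S$ is a quasi-isometry with constants independent of $\omega$ and $S$. We define $\omega_j$, $j\in\Z$, by $\omega_0=\Id$ and $\omega_{j+1}=\omega_j\kappa_j^{-1}$, and we replace $S_j$ by $\omega_jS_j$ and $f_j$ by $\omega_jf_j$. After this all $\kappa_j$ are trivial. So the horospheres have a common center, $S_j=S_0(h_j)$ for some $h_j\in\R$, and with $\tau=\tau_{S_0}$ we have
\begin{equation}\label{steps}
|h_{j+1}-h_j|\le C\quad\text{and}\quad\tau(f_jx,f_{j+1}x)\le h_j+C\quad\text{for all }j\text{ and }x.
\end{equation}

We claim that $j\mapsto h_j$ is a quasi-isometry from $\Z$ to $\R$. We fix $x$ and integers $j$ and $T\ge1$, and we let
$$
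E=\{y:\tau_{H_2}(x,y)\le j+T\}\quad\text{and}\quad m=\max_{j\le i\le j+T}h_i .
$$
The set $E$ has bounded diameter in $H_2(j+T)$. Hence for $y\in E$ the value of $\tau$ at consecutive points of the chain
$$
f_jy,\;f_{j+1}y,\;\dots,\;f_{j+T}y,\;f_{j+T}x
$$
is at most $m+C$. Repeatedly halving the chain and using (H1), we get
$$
\tau(f_jy,f_{j+T}x)\le m+C\log(T+1)+C .
$$
By \eqref{count} applied to $H_2(j)$, the set $E$ contains $\gtrsim e^T$ points which are so far apart in $H_2(j)$ that their images under $f_j$ have pairwise values of $\tau_{S_j}$ greater than $1$. Applying \eqref{count} to $S_j$ we obtain
$$
e^T\lesssim e^{m-h_j}(T+1)^C .
$$
Thus there is $T_0$ such that for each $j$ some $i\in(j,j+T_0]$ satisfies $h_i\ge h_j+1$. Iterating this and using \eqref{steps}, we see that $h_{j'}-h_j\ge(j'-j)/T_0-C$ for all $j'\ge j$. Together with \eqref{steps} this proves the claim.

The union of the horospheres $H_2(j)$ is $1$-dense in $X_2$. We define a map $\Phi$ from this union to $X_1$ by
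$$
\Phi(x_j)=(f_jx)_{h_j}\in S_j .
$$
Its image is coarsely dense by the claim. If two points $x_j,y_{j'}$ are at bounded distance in $X_2$, or if their images are at bounded distance in $X_1$, then $|j-j'|$ is bounded; in the second case this follows from the claim. Then $y_{j'}$ is at bounded distance from $y_j$, and $\Phi(y_{j'})$ is at bounded distance from $\Phi(y_j)$ by \eqref{steps} and (H1). Finally, $d_{X_2}(x_j,y_j)$ and $d_{X_1}(\Phi(x_j),\Phi(y_j))$ are each bounded in terms of the other by (H2), since $f_j$ is a $C$-quasi-isometry. Therefore $\Phi$ gives a quasi-isometry $X_2\to X_1$.

It follows that $\Gamma_2$ is quasi-isometric to $Y_1$. By the theorems of Tukia, Pansu, and Chow \cite{T,P1,Cho}, a finitely generated group quasi-isometric to a rank one symmetric space of dimension at least three acts on it by isometries, properly and cocompactly. Since $\Gamma_2$ is torsion free, the action is free. The manifold $M_2$ is aspherical, so it is homotopy equivalent to $\Gamma_2\backslash Y_1$ and is of symmetric type. Now Proposition \ref{both} gives the commensuration $\alpha$ and the bound on the distance.

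It remains to prove uniqueness. If $q$ is at bounded distance from $\alpha_H$ and from $\alpha'_H$, then $\omega=(\partial\alpha')^{-1}\partial\alpha\in\Lambda$ fixes $\xi_1$ and $\tau_{H_1}(\eta,\omega\eta)$ is bounded above. Let $H_1=H_g$ and $p=(0,t)$. By \eqref{shift} and Lemma \ref{dictionary}, the elements $(gs_p)^{-1}\omega\,(gs_p)$ converge to the identity pointwise on $N$ as $t\to+\infty$. Hence they converge to $\Id$ in $G$, and $\omega=\Id$ by Lemma \ref{discrete}. \hfill$\square$

\subsection{Proof of Theorem \ref{classes}}
The index is finite by Lemma \ref{discrete}. Part (a) is Theorem \ref{main} for $M_1=M_2=M$. By the same theorem, the natural homomorphism from the stabilizer $\Lambda_\xi$ to $QI(H)$ is bijective.

Since $\Lambda$ is a uniform lattice in $G$, the group $\Lambda_\xi$ is either finite or virtually $\Z$. The second case occurs exactly when $\xi$ is fixed by an element of infinite order, or equivalently by a non-trivial element of $\Gamma$. Finally, $\Lambda$ is countable, and the fixed set in $\partial Y$ of each of its non-trivial elements is closed and nowhere dense. Hence $\Lambda_\xi$ is trivial for a residual set of $\xi$. \hfill$\square$

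\section{An application: quasi-isometry types of strong stable leaves}\label{leaves}

Let $W^{ss}$ and $W^s$ be the strong and weak stable foliations of the geodesic flow on the unit tangent bundle of $M$. Each leaf of $W^{ss}$ is dense. Thus all leaves look alike locally: any compact piece of one leaf is approximated by pieces of any other. It is a general problem to decide when the leaves of such a foliation have the same quasi-isometry type, see \cite{AC}. For $W^{ss}$ we obtain a complete answer.

\begin{theorem}\label{foliation}
Suppose that $M$ is of symmetric type. If $M$ is locally symmetric, then all leaves of $W^{ss}$ are quasi-isometric. Otherwise, the union of the leaves quasi-isometric to any given one consists of at most $[\Lambda:\Gamma]$ leaves of $W^s$. In particular, there are then continuum many quasi-isometry types of leaves.
\end{theorem}

\begin{proof}
A leaf of $W^{ss}$ lifts to the set of inward unit normals to a horosphere $H$. Every non-trivial element of $\Gamma$ has an axis and so preserves no horosphere. Hence the leaf is diffeomorphic to $H$, and the diffeomorphism is bi-Lipschitz since the second fundamental form of $H$ is bounded. In a symmetric space of rank one all horospheres are isometric, which gives the first assertion.

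The leaves of $W^s$ correspond to the $\Gamma$-orbits in $\partial X$, via the centers of the horospheres. By Theorem \ref{classes}(a), a quasi-isometry class corresponds to a $\Lambda$-orbit, and this is a union of at most $[\Lambda:\Gamma]$ orbits of $\Gamma$.
\end{proof}

Rigidity for geodesic flows with topologically equivalent horospherical foliations was recently obtained by A.~Gogolev \cite{Go}. Such an equivalence restricts to a quasi-isometry on every leaf. For manifolds as in Theorem \ref{main}, a quasi-isometry between a single pair of leaves, with no continuity or relation to the ambient spaces, already forces the marked length spectra of suitable finite covers to be proportional.

\end{document}
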